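\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathscr F}
\newcommand{\p}{\mathfrak p}
\newcommand{\oo}{\mathfrak o}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\cok}{cok}
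\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title{Anticyclotomic $\lambda$ invariants and random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the random matrix law of Ellenberg--Jain--Venkatesh, for every odd prime $p$, in a family of $\Z_p$-extensions of number fields. The family consists of the order $p$ twists of a $\p$-ramified anticyclotomic Iwasawa module of an imaginary quadratic field. In this family we also prove the refinement of Knospe--Shen--Van Peski, which describes the whole Iwasawa polynomial. For dihedral fields of degree $2p$ we find a different explicit law. All results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
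Let $K$ be an imaginary quadratic field and $p$ an odd prime which splits in $K$ and does not divide $h_K$. Gold \cite{Gold} decided when the cyclotomic $\lambda$ invariant of $K$ equals $1$. Qi \cite{Qi}, using the generalized Bockstein maps of \cite{LLSWW}, showed that each further increase of $\lambda$ is the vanishing of one more Massey product. Such criteria treat one field at a time. The question behind them is how often the successive obstructions vanish, that is, how $\lambda$ is distributed.

Ellenberg, Jain and Venkatesh \cite{EJV} predicted from $p$-adic random matrices that, apart from trivial zeros, $\lambda=j$ with probability
\begin{equation}\label{ejv}
\rho_q(j)=q^{-j}\prod_{i>j}(1-q^{-i}).
\end{equation}
Here $q=p$ for quadratic characters; see \cite{DK} for larger residue fields. Knospe, Shen and Van Peski \cite{KSV} conjecture more: the Iwasawa polynomial should be distributed like the distinguished factor of the characteristic polynomial of a large Haar random matrix. The evidence for both predictions is numerical. The known theorems give infinitely many fields with $\lambda=0$, $\lambda=1$ or $\lambda\ge2$ \cite{Hor,Joc,San}, statistics on the vanishing of Iwasawa invariants \cite{HKR}, or large values through Kida's formula \cite{KR}. To my knowledge, no family of $\Z_p$-extensions of number fields was known to obey \eqref{ejv}.

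We prove both predictions in an anticyclotomic family. We fix $K$ and twist by characters of order $p$. In the cyclotomic tower this produces nothing random, because Kida's formula \cite{Kida} gives $\lambda$ as a sum of local terms. In the anticyclotomic tower inert primes split completely, and ramification at them makes $\mu$ positive, as Iwasawa discovered \cite{Iw}. We show that Kida's formula then acquires a global term, and that this term obeys \eqref{ejv}. The original conjectures, for the cyclotomic towers of varying quadratic fields, are not proved here.

\subsection{The strategy and notations}
The following notation is fixed throughout.
\begin{itemize}
\item $K,p$ are as above, $p\OO_K=\p\bar\p$ and $\p^{h_K}=(\alpha)$. We write $c$ for complex conjugation and $\omega$ for the mod $p$ cyclotomic character.
\item $K_\infty/K$ is the anticyclotomic $\Z_p$-extension and $\gamma$ is a generator of its Galois group. It is totally ramified at $\p$ and $\bar\p$.
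\item $\theta:G_K\to\overline\Q_p^\times$ is a ring class character of order prime to $p$, unramified above $p$. It is \emph{generic} if $\theta(\p)\ne1$ and $\theta^{-1}\neq\theta^{p^i}$ for all $i\ge0$.
\item $\OO=\Z_p[\theta,\zeta]$, where $\zeta$ has order $p$. We put $\pi=\zeta-1$, $k=\OO/\pi$, $q=\#k$, $\Lambda=\OO[[T]]$ and $R=k[[T]]$. The character $\kappa:G_K\to\Lambda^\times$ factors through $\Gal(K_\infty/K)$ and sends $\gamma$ to $1+T$.
\item A rational prime $\ell$ above which $\theta$ is unramified is \emph{admissible} if it is inert in $K$ and $\equiv-1\pmod p$, or split and $\equiv1\pmod p$. The inert ones form the set $\PP$. A split one, $\ell=v\bar v$, is \emph{silent} if $\theta(v)\ne1$ (the word is borrowed from \cite{MR2}).
\end{itemize}

Let $\FF$ be the set of ring class characters $\chi$ of order $p$ which are unramified above $p$ and at the primes where $\theta$ ramifies. As $p\nmid h_K\#\OO_K^\times$, the conductor $N$ of $\chi$ is a product of distinct admissible primes, and each such $N>1$ occurs for $w(N)=\prod_{\ell\mid N}(p-1)$ characters. Let $Q(\chi)$ be the set of inert primes dividing $N$, and put
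\[
\delta(\chi)=\sum_{v\mid N\text{ split},\ \theta(v)=1}\#\{\text{primes of }K_\infty\text{ above }v\},
\]
a sum over primes of $K$. Let $\FF^\circ\subset\FF$ be the subfamily where $\delta(\chi)=0$, that is, where every prime factor of $N$ is inert or silent.

Let $L/K$ be cut out by $\theta\chi$. Let $\mathfrak X$ be the Galois group of the maximal abelian pro-$p$ extension of $LK_\infty$ unramified outside $\p$. It is a module over $\Gal(L/K)\times\Gal(K_\infty/K)$. Let $V_\chi$ be the $\theta\chi$-eigenspace of $\mathfrak X\otimes_{\Z_p}\OO[1/p]$. We study
\[
\lambda(\chi)=\dim V_\chi,\qquad P_\chi(T)=\det\bigl(T-(\gamma-1)\mid V_\chi\bigr).
\]
The proofs show in particular that $\lambda(\chi)$ is finite for almost all $\chi$. They have four steps.

\begin{enumerate}
\item \textit{Kida's formula with a global term.} We show that $\lambda(\chi)=\delta(\chi)+\len Y_{Q(\chi)}$, where $Y_Q$ is a Selmer module over $R$ with the transverse conditions of Mazur--Rubin \cite{MR} at the primes of $Q$. For the usual formula, Selmer complexes were used in this way by Kataoka \cite{Kat}.
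\item \textit{Linking numbers.} The module $Y_Q$ is the cokernel of a matrix of $R$-valued linking numbers of primes. This is a power series version of the R\'edei matrices of \cite{Ger,Mor}.
\item \textit{Equidistribution.} A bilinear estimate shows that the off-diagonal entries at large primes are jointly uniform. The diagonal is not controlled, but the moment method of Wood \cite{Wood} does not need it.
\item \textit{From $R$ to $\Lambda$.} Varying $\chi$ at silent primes fixes the matrix modulo $\pi$ and randomizes its higher digits. The differencing used here is inspired by Smith's method \cite{Smi}.
\end{enumerate}

\subsection{Main theorem and corollaries}
In each statement, $\chi$ is chosen uniformly among the characters of the family with conductor at most $X$, and $X\to\infty$.

\begin{theorem}\label{main1}
Let $\theta$ be generic. For every $j\ge0$, the proportion of $\chi\in\FF^\circ$ with $\lambda(\chi)=j$ tends to $\rho_q(j)$. So does the proportion of $\chi\in\FF$ with $\lambda(\chi)=\delta(\chi)+j$.
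\end{theorem}

\begin{remark}
If $\theta^{p-1}=1$, $\theta^2\ne1$ and $\theta(\p)\ne1$, then $\theta$ is generic and $q=p$. Generic characters exist for every $K$ and $p$. Indeed, take a prime $m\nmid 6ph_K$ modulo which $p$ has odd order, and a split prime $\ell\equiv1\pmod m$ at which $\alpha/\bar\alpha$ is not an $m$-th power. Let $\theta$ have order $m$ and conductor $\ell$.
\end{remark}

As in \cite{KSV}, give the set of distinguished polynomials the topology of the disjoint union of the spaces $(\pi\OO)^j$, $j\geq 0$.

\begin{theorem}\label{main2}
Let $\theta$ be generic. For $\chi\in\FF^\circ$, the law of $P_\chi$ converges weakly. Its limit is the limit as $d\to\infty$ of the law of the distinguished factor of $\det(T-A)$, with $A$ Haar random in $\Mat_d(\OO)$.
\end{theorem}

\begin{remark}
Where the main conjecture is available \cite{Rub,HT}, these are statements about the zeros of Katz's anticyclotomic $p$-adic $L$-functions. We do not use it.
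\end{remark}

For $\theta=1$ the fields $L$ are dihedral of degree $2p$ over $\Q$. Complex conjugation then imposes a symmetry, and the law changes.

\begin{theorem}\label{main3}
Let $\theta=1$ and assume $\alpha^{p-1}\not\equiv1\pmod{\bar\p^2}$, which is Gold's criterion for the cyclotomic $\lambda$ invariant of $K$ to be $1$. Then the proportion of $\chi\in\FF$ with
\[
\lambda(\chi)=\delta(\chi)+\#Q(\chi)-1+j
\]
tends to the coefficient of $z^j$ in
\[
\frac{1-p^{-1}}{1-zp^{-1}}\prod_{i\ge2}\frac{1-p^{-i}}{1-z^2p^{-i}}.
\]
\end{theorem}

For comparison, Euler's identity gives $\sum_j\rho_p(j)z^j=\prod_{i\ge1}(1-p^{-i})/(1-zp^{-i})$.

\subsection{Structure of the paper}
Section \ref{s2} contains the lemmas on random matrices. Sections \ref{s3}, \ref{s4} and \ref{s5} carry out the first three steps. Section \ref{s6} deduces the three theorems, one in each case.

\section{Random matrices and their cokernels}\label{s2}

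In this section $\oo$ is a finite commutative local ring with maximal ideal $\mm$ and residue field $k$. For a $d\times d$ matrix $M$, we write $\cok M$ for the quotient of the free module by the rows of $M$. Thus $\Hom(\cok M,H)$ is the kernel of $M$ on $H^d$.

The first lemma is known \cite{Wood,SW}. We include a short proof.

\begin{lemma}\label{moments}
There is a probability measure $\nu_\oo$ on isomorphism classes of finite $\oo$-modules with the following properties.
\begin{enumerate}
\item[(a)] If random finite modules $Y_X$ satisfy $\E\,\#\Sur(Y_X,H)\to1$ for every finite $H$, then their law tends to $\nu_\oo$ in total variation.
\item[(b)] The law of the cokernel of a uniform $d\times d$ matrix is within $\epsilon_d$ of $\nu_\oo$, where $\epsilon_d\to0$ depends only on $d$ and $q$.
\item[(c)] If $\oo=k[T]/T^n$ and $j<n$, each $H$ of length $j$ has mass $\rho_q(0)/\#\Aut H$, and together they have mass $\rho_q(j)$.
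\end{enumerate}
\end{lemma}

\begin{proof}
Fix $H$. Let $m_j(Y)$ count the pairs consisting of $f\in\Sur(Y,H)$ and a submodule of $\ker f$ with quotient $k^j$. Then $m_j(Y)$ is the sum of $\#\Sur(Y,H')/\#\Aut(H'\to H)$ over the classes of surjections $H'\to H$ with kernel $k^j$. Under the hypothesis of (a), therefore,
\[
\E\,m_j(Y_X)\to \frac{q^{ja}}{\#\GL_j(k)},\qquad a=\dim\Ext^1_\oo(H,k)-\dim\Hom(H,k).
\]
For $d\ge1$ the sequence $q^{\binom j2}\binom dj_q$ is unimodal and has alternating sum $0$. So each partial alternating sum is bounded by its last term. Taking $d=\dim(\ker f\otimes k)$ gives
\[
\Bigl|\#\mathrm{Isom}(Y,H)-\sum_{j\le J}(-1)^jq^{\binom j2}m_j(Y)\Bigr|\le q^{\binom J2}m_J(Y).
\]
Let $X\to\infty$ and then $J\to\infty$. The probability of $Y_X\cong H$ tends to
\[
\nu_\oo(H):=\frac1{\#\Aut H}\sum_{j\ge0}\frac{(-1)^jq^{\binom j2+ja}}{\#\GL_j(k)}.
\]
Uniform $d\times d$ matrices have moments $\#\Sur(\oo^d,H)/\#H^d\to1$. The case $H=k$ shows that the number of generators is tight. Hence $\nu_\oo$ has mass one, and (a) follows.

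Given that a uniform matrix has corank $d'$ modulo $\mm$, its Schur complement is uniform in $\Mat_{d'}(\mm)$. So the distance in (b) is a distance between corank distributions over $k$. In (c) we have $a=0$. The assertions are then Euler's identity and Hall's formula $\sum_{\len H=j}1/\#\Aut H=q^{-j}\prod_{i\le j}(1-q^{-i})^{-1}$.
\end{proof}

\begin{lemma}\label{universal}
Let $M\in\Mat_{s+r}(\oo)$. Let the entries $M_{ij}$ with $i,j>s$ and $i\ne j$ be independent and uniform, and let the others be fixed. Suppose that the first $s$ rows are independent modulo $\mm$, and so are the first $s$ columns. Then
\[
\E\,\#\Sur(\cok M,H)=1+O_H(r\,\#H^s q^{-r}).
\]
\end{lemma}

\begin{proof}
We count the $h\in H^{s+r}$ which generate $H$ and satisfy $Mh=0$. The first $s$ equations are fixed and have $\#H^r$ solutions. For $i>s$, let $H_i$ be generated by the $h_j$ with $j>s$, $j\ne i$. The remaining coordinates $(Mh)_i$ are independent, and each is uniform on a coset of $H_i$.

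If every $H_i$ equals $H$, the probability that they all vanish is $\#H^{-r}$. The number of other $h$ is $O_H(r\,\#H^{s+r}q^{-r})$. Consider one of these. If the $h_j$ with $j>s$ generate $H$, then at most $\len H$ of the $H_i$ are proper, so the probability is $O_H(\#H^{-r})$. Otherwise some surjection $H\to k$ kills these $h_j$. Then $Mh=0$ would give a nontrivial relation among the first $s$ columns, so the probability is $0$.
\end{proof}

The next two lemmas are used only for Theorem \ref{main2}. Let $\Xi=(\Z/p)^m$ and $\oo=R[\Xi]/T^n$. For $a\in\F_p^m$, let $\eta_a:\Lambda[\Xi]\to\Lambda$ send $g\in\Xi$ to $\zeta^{a\cdot g}$.

\begin{lemma}\label{lift}
Let $M$ be a square matrix over $\Lambda[\Xi]$ and $A$ a square matrix over $\oo$, with $(\cok M)\otimes\oo\cong\cok A$. Then $\cok M\cong\cok\hat A$ for some lift $\hat A$ of $A$ to $\Lambda[\Xi]$.
\end{lemma}

\begin{proof}
Row and column operations split identity blocks off $M$ and $A$, and leave matrices $M_0,A_0$ with no unit entry. These have the same size. By Nakayama's lemma, the isomorphism of cokernels lifts to an invertible change of generators. After this change, the rows of $M_0\otimes\oo$ and of $A_0$ generate the same module. Over a local ring, two generating tuples of equal length differ by an invertible matrix. Finally, all the invertible matrices over $\oo$ that we used lift to invertible matrices over $\Lambda[\Xi]$.
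\end{proof}

\begin{lemma}\label{weyl}
Fix $d,n$. Let $\hat A\in\Mat_d(\Lambda[\Xi])$ be any random matrix whose image $A\in\Mat_d(\oo)$ is uniform. Let $a$ be uniform in $(\F_p^\times)^m$ and independent of $\hat A$. Then the distance of the law of $\eta_a(\hat A)\bmod(\pi^n,T^n)$ from the uniform law tends to $0$ as $m\to\infty$, uniformly in the law of $\hat A$.
\end{lemma}

\begin{proof}
Write $A=\sum_{g}A_g\,g$, with the $A_g$ independent and uniform in $\Mat_d(R/T^n)$. Let $\ee$ be a nontrivial additive character of $\Mat_d(\Lambda/(\pi^n,T^n))$. Let $j<n$ be maximal such that $\ee$ is nontrivial on the multiples of $\pi^j$. If $j=0$, then $\ee(\eta_a\hat A)=\ee(\sum A_g)$ has mean $0$.

If $j>0$, divide the $m$ coordinates into $j$ blocks of size at least $\lfloor m/j\rfloor$, and write $a=a_1+\dots+a_j$ accordingly. For an independent copy $a'$,
\[
\prod_{i=1}^j(\zeta^{a_i\cdot g}-\zeta^{a_i'\cdot g})\equiv\pi^j\prod_{i=1}^j(a_i-a_i')\cdot g\pmod{\pi^{j+1}}.
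\]
Applying Cauchy--Schwarz once in each block gives
\[
\bigl|\E_a\,\ee(\eta_a\hat A)\bigr|^{2^j}\le \E_{a,a'}\,\ee\Bigl(\pi^j\sum_gA_g\prod_i(a_i-a_i')\cdot g\Bigr).
\]
Average the right side over $A$. A pair $(a,a')$ contributes $0$ unless $a_i=a_i'$ for some $i$. So the average is at most $j2^{-\lfloor m/j\rfloor}$. Hence all nontrivial Fourier coefficients tend to $0$.
\end{proof}

\section{Size of the Iwasawa module}\label{s3}

\subsection{Selmer complexes}
Fix a finite set $J$ of silent primes. It will be empty except in the proof of Theorem \ref{main2}. Let $\upsilon:G_K\to\Xi=(\Z/p)^J$ be the maximal elementary abelian $p$-quotient of the ring class group of conductor $\prod_{\ell\in J}\ell$. Let $\chi\in\FF$ have conductor $N$ prime to $J$. Put
\[
\Psi=\theta\chi\kappa\upsilon:G_K\to\Lambda[\Xi]^\times,\qquad \RR=R[\Xi],\qquad \psi=\Psi\bmod\pi.
\]
The character $\psi$ does not depend on $\chi$. Ring class fields are generalized dihedral over $\Q$. So for $\varphi\in G_\Q\smallsetminus G_K$ and $g\in G_K$ we have $\Psi(\varphi^2)=1$ and $\Psi(\varphi g\varphi^{-1})=\Psi(g)^{-1}$.

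Let $S_0$ consist of the primes of $K$ above $p$, above $J$, and where $\theta$ ramifies. Let $S=S_0\cup\{v\mid N\}$, and let $D$ be a decomposition group at $\bar\p$. Define $C_S$ as the mapping fibre of
\[
R\Gamma(G_{K,S},\Lambda[\Xi](\Psi))\to R\Gamma(D,\Lambda[\Xi](\Psi)).
\]
This is a perfect complex, and its formation commutes with change of coefficients \cite[\S1.6]{FK}. Tensor products of complexes are derived. For a module $H$, the group $H^1(C_S\otimes H)$ is the group $Z_S(H)$ of cocycles $G_{K,S}\to H(\Psi)$ which vanish on $D$.

Call a perfect complex $C$ \emph{square} if it is represented by a square matrix $M$, placed in degrees $1$ and $2$. Equivalently, $C\otimes k$ has cohomology only in these degrees, of equal dimensions. We then put $\det C=\det M$, up to a unit, and $Y(C)=\cok M$. Thus $\Hom(Y(C),H)=H^1(C\otimes H)$.

By Poitou--Tate duality \cite[Ch.~VIII]{NSW}, the map
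\begin{equation}\label{H2}
H^2(G_{K,S},k(\theta))\to\bigoplus_{v\in S,\ v\ne\p}H^2(K_v,k(\theta))
\end{equation}
is onto. The global and local Euler characteristics in the definition of $C_S$ are both $-1$, and the map on $H^0$ is injective. Hence $C_S$ is square.

For each $\ell\in\PP$ fix a decomposition group in $G_\Q$, a Frobenius element $\varphi_\ell$ in it, and an inertia element $\tau_\ell$ generating the pro-$p$ part of tame inertia. As $p$ is odd, we may conjugate so that $\kappa(\varphi_\ell c)=1$. Put $\sigma_\ell=\varphi_\ell^2$. The maximal pro-$p$ quotient of $G_{K_\ell}$ has generators $\sigma_\ell,\tau_\ell$ and the single relation $\sigma_\ell\tau_\ell\sigma_\ell^{-1}=\tau_\ell^{\ell^2}$.

If $\ell\mid N$, then $\Psi(\sigma_\ell)=1$ and $\zeta'=\Psi(\tau_\ell)$ is a primitive $p$-th root of unity. So $R\Gamma(K_\ell,\Lambda[\Xi](\Psi))$ is the complex
\[
\Lambda[\Xi]\xrightarrow{\ h\mapsto(0,(\zeta'-1)h)\ }\Lambda[\Xi]^2\xrightarrow{\ (h_1,h_2)\mapsto(1-\zeta')h_1\ }\Lambda[\Xi],
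\]
where $h_1,h_2$ are the values of a cochain at $\sigma_\ell,\tau_\ell$. Keeping $h_1$ and the last term gives a quotient complex $[\pi]$. Here $[f]$ denotes the square complex with $1\times1$ matrix $f$.

Let $Q=Q(\chi)$, and let $C'$ be the fibre of $C_S\to\bigoplus_{\ell\in Q}[\pi]$. By \eqref{H2} it is square, and
\begin{equation}\label{det}
\det C_S=\pi^{\#Q}\det C'.
\end{equation}

Modulo $\pi$, the same construction can be made with $S_0\cup Q$ in place of $S$, for any finite $Q\subset\PP$. It gives a square complex $C_Q$ over $\RR$. Put $Y_Q=Y(C_Q)$. For an $\RR$-module $H$,
\[
\Hom(Y_Q,H)=\Sel_Q(H):=\{x\in Z_{S_0\cup Q}(H): x(\sigma_\ell)=0\text{ for all }\ell\in Q\}.
\]
Allowing ramification at a new prime $v$ with $\Nm v\equiv1\pmod p$ changes the cohomology of $\RR(\psi)$ by the complex $[\psi(v)-1]$. This is the excision triangle, and in degree one it is evaluation on inertia. So there is an exact triangle
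\begin{equation}\label{excision}
C_Q\to C'\otimes\RR\to\bigoplus_{v\mid N\text{ split}}[\psi(v)-1].
\end{equation}

\subsection{Kida's formula}
\begin{theorem}\label{kida}
Let $J=\emptyset$ and suppose that $Y_{Q(\chi)}$ is finite. Then
\[
\lambda(\chi)=\delta(\chi)+\len Y_{Q(\chi)}.
\]
If moreover $\theta(\p)\ne1$, then $P_\chi$ is the distinguished factor of $\det C'$.
\end{theorem}

\begin{proof}
For split $v$, the element $\psi(v)-1\in R$ is a unit if $\theta(v)\ne1$. Otherwise its order is the number of primes of $K_\infty$ above $v$. By \eqref{excision}, $\det C'$ is nonzero modulo $\pi$, of order $\delta(\chi)+\len Y_Q$. By \eqref{det}, this is the dimension of $Y(C_S)[1/p]$. It remains to compare that space with $V_\chi$.

Take the Pontryagin dual $\Lambda^\vee$ as coefficient module. By Shapiro's lemma, the cohomology of $\Lambda^\vee(\Psi)$ is the cohomology over $K_\infty$ of $W=(\OO[1/p]/\OO)(\theta\chi)$. Let $\bar\p$ also denote the prime of $K_\infty$ above $\bar\p$. Let $\mathcal S\subset H^1(G_{K_\infty,S},W)$ consist of the classes unramified there.

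At a prime of $S$ not above $p$, inertia acts nontrivially on the divisible group $W$, so its $H^1$ vanishes. Thus $\mathcal S$ consists of the classes unramified outside $\p$. Inflation and restriction to $LK_\infty$ give $\mathcal S^\vee[1/p]\cong V_\chi$.

Since $\det C_S\ne0$, we have $H^2(C_S\otimes\Lambda^\vee)=0$. So restriction to $H^1(K_{\infty,\bar\p},W)$ is onto, and there is an exact sequence
\[
H^0(K_\infty,W)\to H^0(K_{\infty,\bar\p},W)\to Y(C_S)^\vee\to\mathcal S\to H^1_{\rm ur}(K_{\infty,\bar\p},W)\to0.
\]
The first term is finite. The second and last are the kernel and cokernel of $\theta\chi(\bar\p)-1$ on $W$. They have equal coranks, and both vanish if $\theta(\p)\ne1$.
\end{proof}

\section{Linking numbers}\label{s4}

From now on we are in one of two settings: \textbf{(G)} $\theta$ is generic; \textbf{(D)} the hypotheses of Theorem \ref{main3} hold. In (D) there are no silent primes, so $\RR=\F_p[[T]]$.

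\subsection{The linking matrix}
Put $\psi^*=\omega\psi^{-1}$. Define $Z^*$ and $\Sel^*$ like $Z$ and $\Sel$, with $\psi^*$ in place of $\psi$ and with $\p,\bar\p$ exchanged. The corresponding complexes are square for the same reasons.

For $\ell\in\PP$, the cup product on $H^1(K_\ell,\F_p)$ is alternating and perfect. After replacing each $\tau_\ell$ by a suitable power, the reciprocity law gives
\begin{equation}\label{recip}
\sum_{\ell\in\Sigma}\bigl(x(\sigma_\ell)x^*(\tau_\ell)-x(\tau_\ell)x^*(\sigma_\ell)\bigr)=0
\end{equation}
for finite $\Sigma\subset\PP$, $x\in Z_{S_0\cup\Sigma}(\RR)$ and $x^*\in Z^*_{S_0\cup\Sigma}(\RR)$, and likewise over $k$. Indeed, $x$ vanishes at $\bar\p$ and $x^*$ vanishes at $\p$. At the other primes of $S_0$, the restriction of $\theta$ is neither $1$ nor $\omega$, so the local cohomology is zero.

\begin{lemma}\label{coordinates}
Let $B\subset\Sigma\subset\PP$ be finite, with $\Sel_B(k)=0$. For every $H$, the values $x(\sigma_\ell)$ for $\ell\in B$ and $x(\tau_\ell)$ for $\ell\in\Sigma\smallsetminus B$ define an isomorphism $Z_{S_0\cup\Sigma}(H)\cong H^\Sigma$. The same holds with stars.
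\end{lemma}

\begin{proof}
The square complex $C_B$ has $H^1(C_B\otimes k)=0$, so it is acyclic. This gives the case $\Sigma=B$. By excision, it also shows that the cocycles in $Z_{S_0\cup\Sigma}(H)$ which vanish at the $\sigma_\ell$, $\ell\in B$, map isomorphically onto $H^{\Sigma\smallsetminus B}$.
\end{proof}

Fix $n\ge1$. Let $E/K$ be cut out by $\omega$ and $\psi\bmod T^{2n+1}$. It is Galois over $\Q$. We will often use that
\begin{equation}\label{conj}
x(ghg^{-1})=\psi(g)x(h)\quad\text{when }\psi(h)=1,
\end{equation}
and the same formula for $x^*$ and $\psi^*$.

\begin{lemma}\label{independent}
In \textup{(G)}, let $x\in Z_{S_0\cup\Sigma}(k)$ be nonzero. Then $g\mapsto x(g\cdot cgc)$ maps $G_E$ onto $k$. The same holds for nonzero $x^*\in Z^*_{S_0\cup\Sigma}(k)$, and the two maps together are onto $k^2$.
\end{lemma}

\begin{proof}
The cocycle $x$ vanishes on $D$, where $\theta$ is nontrivial, so it is not a coboundary. As $E/K$ is abelian and $\theta\ne1$, we have $H^1(E/K,k(\theta))=0$. Hence $x$ maps $G_E$ onto the simple $\F_p[G_K]$-module $k(\theta)$. The same argument applies to $x^*$. So $x(g)$, $x(cgc)$, $x^*(g)$ and $x^*(cgc)$ define equivariant surjections onto
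\[
k(\theta),\quad k(\theta^{-1}),\quad k(\omega\theta^{-1}),\quad k(\omega\theta).
\]
These simple modules are pairwise non-isomorphic, because $\theta$ is generic and $\omega$ is ramified at $\p$. The map to their product is therefore onto.
\end{proof}

The following reduction is the core vertex argument of \cite{MR}.

\begin{lemma}\label{core}
There is a finite $B\subset\PP$ with $\Sel_B(k)=\Sel^*_B(k)=0$. In \textup{(D)} one can take $B=\emptyset$.
\end{lemma}

\begin{proof}
In (D), the class of $\bar\p$ generates the $p$-part of the ray class group modulo $\p^2$, so $\Sel_\emptyset(k)=0$. An element of $\Sel^*_\emptyset(k)$ is the Kummer class of a $p$-unit which is a $p$-th power in $K_\p$. It is represented by a power of $\bar\alpha$, so it is trivial by Gold's condition.

In (G), choose $B$ with $\dim\Sel_B(k)$ minimal. Suppose that there are nonzero $x\in\Sel_B(k)$ and $x^*\in\Sel^*_B(k)$. By Lemma \ref{independent}, \eqref{conj} and Chebotarev's theorem for the coset $cG_E$, there is $\ell\in\PP\smallsetminus B$ with $x(\sigma_\ell)x^*(\sigma_\ell)\ne0$. Pairing with $x^*$ in \eqref{recip} shows that every element of $\Sel_{B\cup\{\ell\}}(k)$ is unramified at $\ell$. So this space is a proper subspace of $\Sel_B(k)$, a contradiction.

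Thus one of the two spaces is zero. If the other contains a nonzero element, choose $\ell\notin B$ at whose $\sigma_\ell$ it does not vanish. On the side which is zero, Lemma \ref{coordinates} for $\Sigma=B\cup\{\ell\}$ gives a cocycle with coordinate $1$ at $\ell$ and $0$ on $B$. This contradicts \eqref{recip}.
\end{proof}

Fix such a $B$. Put $(\sigma'_\ell,\tau'_\ell)=(\sigma_\ell,\tau_\ell)$ for $\ell\notin B$, and $(\sigma'_\ell,\tau'_\ell)=(\tau_\ell^{-1},\sigma_\ell)$ for $\ell\in B$. By Lemma \ref{coordinates}, each $\ell\in\PP$ has a unique $\xi_\ell\in Z_{S_0\cup B\cup\{\ell\}}(\RR)$ which is $1$ at $\tau'_\ell$ and $0$ at the other $\tau'_{\ell'}$. Define $\xi^*_\ell$ in the same way. By \eqref{recip},
\begin{equation}\label{lk}
\lk(\ell,\ell'):=\xi_{\ell'}(\sigma'_\ell)=\xi^*_\ell(\sigma'_{\ell'}).
\end{equation}
An element of $\Sel_Q(H)$ is a sum $\sum h_\ell\xi_\ell$ over the symmetric difference $Q\triangle B$ which vanishes at $\sigma'_\ell$ for all $\ell\in Q\triangle B$. Hence
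\begin{equation}\label{presentation}
Y_Q\cong\cok\bigl(\lk(\ell,\ell')\bigr)_{\ell,\ell'\in Q\triangle B}.
\end{equation}

In (G), put $[\ell,\ell']=\lk(\ell,\ell')$ and $\oo=\RR/T^n$, and let $\pr$ be the identity of $\RR$.

\subsection{The symmetry in the dihedral setting}
Assume (D). Let $\iota$ be the involution of $R$ which inverts $1+T$. Put $t=(1+T)-(1+T)^{-1}$ and $R^+=\F_p[[t^2]]$, so that $R=R^+\oplus tR^+$. Define $\pr(f+tg)=g$ for $f,g\in R^+$, and put
\[
[\ell,\ell']=\pr\lk(\ell,\ell'),\qquad \oo=R^+/t^{2n}.
\]

\begin{lemma}\label{rankone}
There are functions $u,v:\PP\to R^+$ with $\lk(\ell,\ell')=t[\ell,\ell']+u(\ell)v(\ell')$. Modulo $t$ we have $u(\ell)=x_0(\sigma_\ell)$ and $v(\ell)=x_0^*(\sigma_\ell)$, for fixed cocycles $x_0,x_0^*$ with values in $\F_p$ and $\F_p(\omega)$. The characters $x_0(g\cdot cgc)$ and $x_0^*(g\cdot cgc)$ of $G_E$ are nonzero and unramified outside $p$.
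\end{lemma}

\begin{proof}
The formula $x^c(g)=\iota\,x(cgc)$ defines a semilinear involution on cocycles with values in $R(\kappa)$. As $\kappa(\varphi_\ell c)=1$ and $\ell\equiv-1\pmod p$, \eqref{conj} gives
\[
x^c(\sigma_\ell)=\iota\,x(\sigma_\ell),\qquad x^c(\tau_\ell)=-\iota\,x(\tau_\ell).
\]
So $\xi^+_{\ell'}=(\xi_{\ell'}+\xi_{\ell'}^c)/2$ is unramified outside $p$, and its value at $\sigma_\ell$ is the $R^+$-component of $\lk(\ell,\ell')$.

Since $C_\emptyset$ is acyclic, cocycles of $G_{K,S_0}$ restrict bijectively to cocycles of $D$. The maximal pro-$p$ quotient of $D$ is free of rank two. Hence these cocycles form a free $R$-module of rank two, with reduction $\Hom(G_{K,S_0},\F_p)$. Take as basis $z_0=(\kappa-1)/t$ and a lift $z=z^c$ of the character $x_0$ of the first cyclotomic layer. We have $z_0^c=-z_0$ and $z_0(\sigma_\ell)=0$. The coefficient $v(\ell')$ of $z$ in $\xi^+_{\ell'}$ therefore lies in $R^+$, and the formula holds with $u(\ell)=z(\sigma_\ell)$. The claim on $x_0$ holds because $x_0(g\cdot cgc)=2x_0(g)$ and $E$ does not contain the first cyclotomic layer.

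Choose $\ell_0\in\PP$ with $\ell_0^{p-1}\not\equiv1\pmod{p^2}$. Then $u(\ell_0)$ is a unit, and by \eqref{lk} we can take $x_0^*=\xi^*_{\ell_0}/u(\ell_0)\bmod t$. This is the Kummer class of some $\beta=\ell_0^i\bar\alpha^j$ which is a $p$-th power in $K_\p$, with $p\nmid i$. Since $\ell_0$ is not a $p$-th power in $\Q_p$, we get $p\nmid j$. On $G_E$, the map $x_0^*(g\cdot cgc)$ is the Kummer character of $\beta/\bar\beta=(\bar\alpha/\alpha)^j$. This $p$-unit is not a $p$-th power in $K$. As $\mu_p\not\subset K$, it is not one in the abelian extension $E$ either.
\end{proof}

\subsection{Linking numbers as Hecke characters}
We return to both settings. The image of $\varphi_\ell$ in $\Gal(E/\Q)$ is an involution, which we call the \emph{type} of $\ell$. In (D) it is always $c$.

Fix a type $\varrho$, with fixed field $F$, and let $\Ver:G_F\to G_E^{\rm ab}$ be the transfer. A prime $\ell$ of type $\varrho$ determines a degree one prime $\fl$ of $F$, with Frobenius $\varphi_\ell$, and $\Ver\varphi_\ell=\sigma_\ell$. For additive characters $\ee,\ee^*$ of $\oo$ and $\ell'\in\PP\smallsetminus B$, define a character of $G_F$ by
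\[
\eta_{\ell'}(g)=\ee\bigl(\pr\xi_{\ell'}(\Ver g)\bigr)\,\ee^*\bigl(\pr\xi^*_{\ell'}(\Ver g)\bigr).
\]
Its order divides $p$. It is a ray class character modulo $\mathfrak f_0\ell'$, for a fixed $\mathfrak f_0$ supported above $S_0\cup B$. For $\ell\in\PP\smallsetminus B$ of type $\varrho$ with $\ell\ne\ell'$, \eqref{lk} gives
\begin{equation}\label{hecke}
\eta_{\ell'}(\fl)=\ee([\ell,\ell'])\,\ee^*([\ell',\ell]).
\end{equation}

\begin{lemma}\label{ramified}
If $\ee,\ee^*$ are not both trivial, then $\eta_{\ell'}$ ramifies at some prime above $\ell'$.
\end{lemma}

\begin{proof}
Let $g_0\varphi_{\ell'}$ lift $\varrho$, with $g_0\in G_K$. By \eqref{conj}, the value of $\eta_{\ell'}$ at the inertia element $g\tau_{\ell'}g^{-1}$, for $g\in G_K$, is
\[
\ee\bigl(\pr(\psi(g)-\psi(g_0)\psi(g)^{-1})\bigr)\;\ee^*\bigl(\pr(\psi^*(g)-\psi^*(g_0)\omega(g)\psi(g))\bigr).
\]

In (G), consider the $\F_p$-span of the vectors $(\psi,\psi^{-1},\psi^*,\omega\psi)(g)$ in $\oo^4$. It projects onto each factor, because $\theta,\kappa,\upsilon$ cut out independent extensions. As in Lemma \ref{independent}, no two of the four factors have a composition factor in common. So the span is $\oo^4$, and some value is not $1$.

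In (D) we take $g_0=1$. The value is $\ee(f)\ee^*(-\omega(g)f)$, where $f=(\kappa(g)-\kappa(g)^{-1})/t$. For either choice of $\omega(g)=\pm1$, these $f$ span $\oo$. If all values were $1$, we would have $\ee=\ee^*=(\ee^*)^{-1}$, and both characters would be trivial.
\end{proof}

Let $\Sigma\subset\PP$ be finite. By a \emph{form on $\Sigma$} we mean a $k$-valued function of $\ell\in\PP\smallsetminus(\Sigma\cup B)$ of one of the shapes
\[
\sum_{\ell'\in\Sigma}b_{\ell'}[\ell,\ell']+b\,u(\ell)\bmod\mm,\qquad \sum_{\ell'\in\Sigma}b_{\ell'}[\ell',\ell]+b\,v(\ell)\bmod\mm,
\]
with coefficients in $k$, not all zero. The term with $b$ is omitted in (G).

\begin{lemma}\label{forms}
Let $f$ be a form on $\Sigma$, and let $F$ be the fixed field of $c$. There is a character $\eta$ of $G_F$ of order $p$, unramified outside $S_0\cup B\cup\Sigma$, with the following property. If $\ell$ lies outside these primes and below a degree one prime $\fl$ of $F$ which is inert in $E$ and has $\eta(\fl)\ne1$, then $\ell\in\PP$ and $f(\ell)\ne0$.
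\end{lemma}

Here and below we discard the finitely many $\ell$ that ramify in $E$.

\begin{proof}
By \eqref{lk} and Lemma \ref{rankone}, $f(\ell)=x(\sigma_\ell)$, where $x$ is the corresponding combination of the $\pr\xi_{\ell'}$ and $x_0$, or of the $\pr\xi^*_{\ell'}$ and $x_0^*$. Let $\eta$ be the composite of $x\circ\Ver$ with a nontrivial character of $k$. In (G) it is nontrivial by Lemma \ref{independent}. In (D) it is nontrivial by Lemma \ref{ramified} if some $b_{\ell'}\ne0$, and by Lemma \ref{rankone} otherwise.

A prime $\fl$ as in the statement has Frobenius $c$ in $\Gal(E/\Q)$, so $\ell\in\PP$. A Frobenius element at $\fl$ is $g\varphi_\ell g^{-1}$ for some $g\in G_K$. In (D) this forces $\kappa(g)\equiv1\pmod{T^{2n+1}}$. In both settings, \eqref{conj} shows that $x(g\sigma_\ell g^{-1})$ is a $k^\times$-multiple of $f(\ell)$.
\end{proof}

\section{Equidistribution of linking numbers}\label{s5}

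We use two classical estimates for a ray class character $\eta$ modulo $\mathfrak f$ of a fixed number field $F$ of degree $d$. If $\eta$ is not principal, Landau's theorem \cite{Lan} implies
\begin{equation}\label{landau}
\sum_{\Nm\mathfrak a\le x}\eta(\mathfrak a)\ll \Nm\mathfrak f\cdot x^{1-1/d}.
\end{equation}
If $\eta$ is not real and $\Nm\mathfrak f\le\exp\sqrt{\log x}$, then \cite[\S5.10]{IK}, for some $c_F>0$,
\begin{equation}\label{pnt}
\sum_{\Nm\fl\le x}\eta(\fl)\log\Nm\fl\ll x\exp(-c_F\sqrt{\log x}).
\end{equation}

\subsection{A bilinear estimate}
The use of H\"older's inequality below follows \cite[\S21]{FI}.

\begin{lemma}\label{bilinear}
There is $\epsilon>0$ such that, for $\ee,\ee^*$ not both trivial, $2\le y\le Z$ and $|a_\ell|,|b_{\ell}|\le1$,
\[
\sum_{\substack{\ell\ne\ell'\in\PP\smallsetminus B\\ \ell,\ell'>y,\ \ell\ell'\le Z}}a_\ell b_{\ell'}\,\ee([\ell,\ell'])\,\ee^*([\ell',\ell])\ll Zy^{-\epsilon}(\log Z)^2.
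\]
\end{lemma}

\begin{proof}
First consider the sum $\Theta$ over a rectangle $\ell\le U$, $\ell'\le U'$. By symmetry we may assume $U'\le U$, and we may fix the type of $\ell$. Let $j=d(2d+1)$. By \eqref{hecke} and H\"older's inequality,
\[
|\Theta|^{2j}\le U'^{\,2j-1}\sum_{\ell'\le U'}\Bigl|\sum_{\Nm\mathfrak a\le U^j}a_{\mathfrak a}\eta_{\ell'}(\mathfrak a)\Bigr|^2,\qquad|a_{\mathfrak a}|\le j!.
\]
The sum over $\ell'$ is at most $\sum|a_{\mathfrak a}|^2\ll U^j$ times the norm of the Gram matrix of the $\eta_{\ell'}$. By Lemma \ref{ramified}, $\eta_{\ell'}\bar\eta_{\ell''}$ is not principal when $\ell'\ne\ell''$. By \eqref{landau}, each row of the Gram matrix has absolute sum $\ll U^j+U'^{\,2d+1}U^{j-j/d}\ll U^j$. Thus $\Theta\ll UU'^{\,1-1/2j}$.

Now put $\Delta=y^{-1/6j}$, and cut both ranges at the points $y(1+\Delta)^i$. There are $O(\Delta^{-2}\log^2Z)$ boxes inside the region $\ell\ell'\le Z$, and each contributes $O(Zy^{-1/2j})$. The remaining pairs have $\ell\ell'>Z(1+\Delta)^{-2}$, so their number is $O(\Delta Z\log Z+Z/y)$.
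\end{proof}

\subsection{The law of the cokernel}
Let $\mathcal A$ be a set of admissible primes which contains $\PP$, is disjoint from $J$, and has a natural density. Choose a squarefree product $N\le X$ of primes of $\mathcal A$ with probability $w(N)/W(X)$, where $W(X)$ is the total weight. Let $Q$ be its set of inert prime factors.

In (G), let $M(N)$ be the matrix in \eqref{presentation}. In (D), fix $a,b\in R^+$, at least one of them a unit, and put
\begin{equation}\label{border}
M(N)=\begin{pmatrix}b&1&0\\ a&0&\mathbf v^{\mathsf T}\\ 0&\mathbf u&A^+\end{pmatrix},
\end{equation}
where $A^+=([\ell,\ell'])$, $\mathbf u=(u(\ell))$ and $\mathbf v=(v(\ell))$ are indexed by $Q$.

\begin{theorem}\label{equi}
As $X\to\infty$, the law of $\cok M(N)\otimes\oo$ tends to $\nu_\oo$.
\end{theorem}

\begin{proof}
Put $\LL=\log\log X$ and $y=\exp(\LL^3)$. Write $Q=Q_0\sqcup Q_1$, where $Q_1$ consists of the primes greater than $y$. Put $r=\#Q_1$. Order the indices of $M(N)$ so that $Q_1$ comes last, and let $s=\#Q_0+O(1)$ be the number of other indices.

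Wirsing's theorem \cite{Wir} gives $W(X)\asymp(X/\log X)\prod_{\ell\in\mathcal A,\,\ell\le X}(1+(p-1)/\ell)$. Combine this with the standard upper bound for nonnegative multiplicative functions \cite[Theorem 01]{HaT}. For multiplicative $g\ge0$ bounded on primes, and $\sqrt X\le x\le X$, we get
\begin{equation}\label{upper}
\sum_{N\le x}w(N)g(N)\ll\frac xXW(X)\exp\Bigl(\sum_{\ell\in\mathcal A,\ \ell\le X}\frac{(p-1)(g(\ell)-1)}\ell\Bigr).
\end{equation}

\emph{The number of primes.} The set $\PP$ has density $1/(2p-2)$. By \eqref{upper}, the means of $2^{\#Q_0}$, $2^r$ and $2^{-r}$ are $O(\LL^{3/2})$, $O(e^{\LL/2})$ and $O(\LL e^{-\LL/4})$. So with probability $1-o(1)$,
\begin{equation}\label{typical}
\#Q_0\le\sqrt\LL,\qquad \LL/4\le r\le\LL.
\end{equation}

\emph{The first $s$ rows and columns.} Fix $Q_0$ satisfying \eqref{typical}, with product $N_0$, and fix a form $f$ on $Q_0\triangle B$. The character $\eta$ of Lemma \ref{forms} has conductor of norm $\exp(O(\LL^4))$. Its nontrivial powers are not real, and neither are their products with the quadratic character of $E/F$. Apply \eqref{pnt} to these characters for $x\ge\exp(\LL^{10})$. We obtain
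\[
\sum_{\ell\in\PP,\ y<\ell\le X,\ f(\ell)\ne0}\frac1\ell\ge c_1\LL,
\]
with $c_1>0$ independent of $Q_0$ and $f$. By \eqref{upper} with $x=X/N_0$, the probability that this $Q_0$ occurs and that $f$ vanishes on $Q_1$ is $O(w(N_0)N_0^{-1}e^{-c_1\LL})$. There are $O(q^{\#Q_0})$ forms, and
\[
\sum_{Q_0}w(N_0)q^{\#Q_0}/N_0\le(\log y)^{O(1)}=\LL^{O(1)}.
\]
So with probability $1-o(1)$, no form on $Q_0\triangle B$ vanishes on $Q_1$. Then the first $s$ rows of $M(N)$ are independent modulo $\mm$, and so are the first $s$ columns. In (D) we also use that the first row and the first column of \eqref{border} are nonzero modulo $\mm$.

\emph{The remaining entries.} Fix a finite $\oo$-module $H$. For $M\in\Mat_{s+r}(\oo)$, let $\Phi(M)=\#\Sur(\cok M,H)$ if the first $s$ rows and columns are independent in this sense, and let $\Phi(M)=0$ otherwise. Expand $\Phi$ in additive characters of $\Mat_{s+r}(\oo)$. Under \eqref{typical}, the absolute values of the coefficients have sum $\exp(O(\LL^2))$.

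Call the positions $(i,j)$ with $i,j>s$ and $i\ne j$ free. The characters which are trivial at all free positions sum to the average of $\Phi$ over the free entries. By Lemma \ref{universal}, this average is $1+o(1)$ when the independence condition holds. It is $0$ otherwise.

Consider any other character, nontrivial at the free position $(s+i,s+j)$. Write $N=N'\ell_1\cdots\ell_r$, and sum over all orderings of $Q_1$ with weight $1/r!$. Fix $N'$, $r$ and all the primes except $\ell_i$ and $\ell_j$. Every entry other than $[\ell_i,\ell_j]$ and $[\ell_j,\ell_i]$ depends on at most one of these two primes. So Lemma \ref{bilinear} bounds the sum over them by
\[
O\Bigl(\frac{Xy^{-\epsilon}(\log X)^2}{N'\prod_{h\ne i,j}\ell_h}\Bigr).
\]
Summing over the fixed variables, with their weights, gives $Xy^{-\epsilon}(\log X)^{O(1)}$. All such characters together contribute $X\exp(-\epsilon\LL^3+O(\LL^2))=o(W(X))$.

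Thus, conditionally on an event of probability $1-o(1)$ which does not depend on $H$, the mean of $\#\Sur(\cok M(N),H)$ tends to $1$. Lemma \ref{moments}(a) completes the proof.
\end{proof}

\section{Application to the three families}\label{s6}

\subsection{Case 1: the $\lambda$ invariant for generic $\theta$}
\begin{proof}[Proof of Theorem \ref{main1}]
Take $J=\emptyset$. Let $\mathcal A$ be the set of all admissible primes for $\FF$, and the set of inert and silent ones for $\FF^\circ$. Choose $n>j$. By Nakayama's lemma, $Y_Q$ has length $j$ if and only if $Y_Q/T^n$ does. By \eqref{presentation}, Theorem \ref{equi} and Lemma \ref{moments}(c), the probability of this tends to $\rho_q(j)$. These limits have sum $1$, so $Y_Q$ is finite with probability tending to $1$. Now apply Theorem \ref{kida}.
\end{proof}

\begin{remark}
The proof answers the question about Massey products from the introduction, in this family. Suppose that $\Sel_Q(k)$ is spanned by one nonzero class $x$. A lift of $x$ to $\Sel_Q(R/T^e)$ is a proper defining system, in the sense of \cite{LLSWW,Qi}, for the Massey product of $e$ copies of the anticyclotomic character with $x$. The obstruction to lifting one step further lies in $H^2(C_Q\otimes k)\cong k$. By Lemma \ref{moments}(c), $Y_Q\cong R/T^e$ with limiting probability proportional to $q^{-e}$. So each obstruction vanishes with probability exactly $1/q$, given that the previous ones do.
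\end{remark}

\subsection{Case 2: the Iwasawa polynomial}
\begin{proof}[Proof of Theorem \ref{main2}]
Fix $n$ and put $\Lambda_n=\Lambda/(\pi^n,T^n)$. Let $C'_\chi$ be the complex $C'$ attached to $\chi$ and $J=\emptyset$. We first show that the law of $Y(C'_\chi)\otimes\Lambda_n$ tends to $\nu_{\Lambda_n}$.

Fix $\epsilon>0$ and choose $d$ with $\epsilon_d<\epsilon$. Choose $m_0$ such that the distance in Lemma \ref{weyl} is less than $\epsilon$ for $m\ge m_0$. Silent primes have positive density. By \eqref{upper}, there is therefore $y_0$ such that, for large $X$, the conductor of $\chi$ has at least $m_0$ silent factors below $y_0$ with probability greater than $1-\epsilon$.

Condition on the set $J$ of these factors. There are finitely many choices, and we may assume $m=\#J\ge m_0$. Then $\chi=\chi'\cdot(\eta_a\circ\upsilon)$, where $a$ is uniform in $(\F_p^\times)^m$ and independent of $\chi'$. The conductor of $\chi'$ is distributed as in Theorem \ref{equi}, with bound $X/\prod_{\ell\in J}\ell$ and with $\mathcal A$ consisting of $\PP$ and the remaining silent primes above $y_0$.

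Let $\tilde C$ be the complex $C'$ over $\Lambda[\Xi]$ attached to $\chi'$ and $J$. Its specialization by $\eta_a$ is $C'_\chi$. Silent primes contribute acyclic terms to \eqref{excision}, so $Y(\tilde C)\otimes\RR\cong Y_Q$.

By Theorem \ref{equi} and Lemma \ref{moments}(b), for large $X$ we can couple $\chi'$ with a uniform $A\in\Mat_d(\RR/T^n)$, independently of $a$, so that $Y_Q/T^n\cong\cok A$ with probability greater than $1-2\epsilon$. Here it matters that $\epsilon_d$ does not depend on $\Xi$. On this event, Lemma \ref{lift} gives a lift $\hat A$ with $\cok\hat A\cong Y(\tilde C)$, and hence
\[
Y(C'_\chi)\cong\cok\eta_a(\hat A).
\]
Off this event choose any lift. By Lemma \ref{weyl} and Lemma \ref{moments}(b), the law of $Y(C'_\chi)\otimes\Lambda_n$ is within $5\epsilon$ of $\nu_{\Lambda_n}$. This proves the claim.

Now let $A$ be Haar random in $\Mat_d(\OO)$, and let $H$ be a finite $\Lambda_n$-module. If $h\in H^d$ satisfies $Ah=Th$, then the $\OO$-span of its entries is stable under $T$. If that span is $H$, then $Ah$ is uniform. So
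\[
\E\,\#\Sur_\Lambda(\cok(T-A),H)=\#\Sur_\OO(\OO^d,H)/\#H^d\to1,
\]
and $\cok(T-A)\otimes\Lambda_n$ also has limiting law $\nu_{\Lambda_n}$.

Taking Fitting ideals, the ideals generated in $\Lambda_n$ by $\det C'_\chi$ and by $\det(T-A)$ have the same limiting law, for every $n$. By Theorem \ref{main1}, the Weierstrass degrees are tight. A distinguished polynomial of degree $j$ is determined modulo $\pi^i$ by its ideal in $\Lambda_n$ once $n>i(j+1)$. The result now follows from Theorem \ref{kida}.
\end{proof}

\subsection{Case 3: dihedral fields}
\begin{proof}[Proof of Theorem \ref{main3}]
Put $D_1=\det A^+$ and $D_2=\mathbf v^{\mathsf T}\operatorname{adj}(A^+)\mathbf u$. Let $\ord$ be the normalized valuation of $R^+$, and put $d_i=\ord D_i$. By Lemma \ref{rankone} and \eqref{presentation}, $Y_Q$ is the cokernel of $tA^++\mathbf u\mathbf v^{\mathsf T}$. The determinant of this matrix is $t^{\#Q-1}(tD_1+D_2)$. So
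\[
\len Y_Q=\#Q-1+\min(2d_1+1,\,2d_2).
\]
Define
\[
f_X(z)=\sum_j\Pr(d_2=j\le d_1)z^j,\qquad g_X(z)=\sum_j\Pr(d_1=j<d_2)z^j.
\]
We must find the coefficientwise limit of $f_X(z^2)+zg_X(z^2)$.

The matrix \eqref{border} has determinant $-(aD_1+bD_2)$. By Theorem \ref{equi} and Lemma \ref{moments}(c), $\ord(aD_1+bD_2)$ has limiting generating function
\[
\mathcal E(z)=\prod_{i\ge1}\frac{1-p^{-i}}{1-zp^{-i}}
\]
for each fixed pair $(a,b)$ containing a unit. Each coefficient depends on only finitely many digits of $(a,b)$, so we may also average over such pairs. Put $\mathcal G(z)=(1-p^{-1})/(1-zp^{-1})$. It is the generating function of the valuation of a Haar random element of $R^+$.

Take $b=1$ and $a$ Haar random in $t^2R^+$. The valuation is $d_2$ if $d_2\le d_1$. Otherwise it is $d_1+1$ plus an independent variable with generating function $\mathcal G$. Next take $a=1$ and $b$ Haar random in $R^+$. The valuation is $d_1$ if $d_1<d_2$. Otherwise it is $d_2$ plus such a variable. Therefore
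\[
f_X+z\mathcal Gg_X\to\mathcal E,\qquad g_X+\mathcal Gf_X\to\mathcal E.
\]
The determinant $1-z\mathcal G^2$ of this system is an invertible power series. Solving gives
\[
f_X\to f=\mathcal E\,\frac{1-z\mathcal G}{1-z\mathcal G^2}=\mathcal E\,\frac{1-zp^{-1}}{1-zp^{-2}},\qquad g_X\to\mathcal E\,\frac{1-\mathcal G}{1-z\mathcal G^2}=\frac fp.
\]
The required limit is $(1+z/p)f(z^2)$, which is the series in the theorem. Its value at $z=1$ is $1$, so $Y_Q$ is finite with probability tending to $1$. Theorem \ref{kida} completes the proof.
\end{proof}

\end{document}
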